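# Large (t+1)-connected graphs have K_t minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every sufficiently large $(t+1)$-connected graph has a $K_t$ minor. The connectivity is best possible for every $t\ge5$. We also prove that every sufficiently large $(2k+3)$-connected graph is $k$-linked, that $2k+2$ suffices for graphs of bounded degree, and that every sufficiently large $(2s+3)$-connected graph has a $K_{s,m}$ minor. All of these follow from one structure theorem about rays in a limit graph. The proof does not use the graph minor structure theorem.

## 1. Introduction

A graph is *$k$-linked* if any $k$ disjoint pairs of vertices can be joined by $k$ disjoint paths.

**Theorem 1.** For every $t$ there is $N$ such that every $(t+1)$-connected graph with at least $N$ vertices has a $K_t$ minor.

**Theorem 2.** For every $k$, every sufficiently large $(2k+3)$-connected graph is $k$-linked. For all $k$ and $\Delta$, every sufficiently large $(2k+2)$-connected graph of maximum degree at most $\Delta$ is $k$-linked.

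**Theorem 3.** For all $s$ and $m$, every sufficiently large $(2s+3)$-connected graph has a $K_{s,m}$ minor.

Theorem 1 is sharp: the join of $K_{t-5}$ with a 5-connected planar graph is $t$-connected and has no $K_t$ minor. The bound $2k+3$ is within one of optimal [7], and $2s+3$ is within two [2].

**Previous results.** Böhme, Kawarabayashi, Maharry and Mohar [2] proved that large $\frac{31}{2}(s+1)$-connected graphs have $K_{s,m}$ minors. Hence connectivity about $15.5\,t$ forces a $K_t$ minor in large graphs. To my knowledge this was the best proved bound for general $t$.

Around 2010 Norin and Thomas announced that every large $t$-connected graph with no $K_t$ minor can be made planar by deleting $t-5$ vertices (see [8]). This would imply Theorem 1, and their work on non-planar extensions [11] provides tools for it. No proof has appeared. The case $t=5$ follows from Wagner's theorem. The case $t=6$ is due to Kawarabayashi, Norin, Thomas and Wollan [8], and $t=7$ to Erginsoy [6], in a preprint of December 2026.

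Thomas and Wollan [15] proved that $10k$-connected graphs are $k$-linked. Thomassen conjectured that $2k+2$ suffices for large graphs. Fröhlich, Kawarabayashi, Müller, Pott and Wollan [7] proved the bound $2k+3$ for large graphs of bounded tree-width. They report that Norin and Thomas expected their methods to give $2k+3$ in general.

**What is new.** This paper gives the first proof of Theorem 1 for $t\ge8$. It removes the tree-width hypothesis from [7], proves Thomassen's conjecture for bounded degree, and lowers the coefficient $15.5$ of [2] to the optimal value $2$. I do not prove the full announced description of $t$-connected graphs, or Thomassen's conjecture for unbounded degree. The proof gives no explicit $N$.

**Method.** We pass to a one-ended limit graph and record which of its rays can be made adjacent. We reroute the rays so that the limit splits into pieces with an interval structure, joined by planar sheets. A single count then shows that some group of rays is richly connected.

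Sliding tokens along parallel paths follows [3, 7, 8], and it was applied to rays in [4]. The rerouting adapts Tutte's maximal-bridge argument. The planarity of sheets uses the tripod argument of [13] and [11, (4.2)]; related planarity lemmas appear in [7].

## 2. Tools

$N(X)$ is the set of vertices outside $X$ with a neighbour in $X$. "Almost all" means all but finitely many, and "far" means outside a suitably large finite set. We use Menger's theorem for rays: in a locally finite graph, the maximum number of disjoint rays starting in a finite set equals the minimum size of a set meeting all such rays.

**(T1)** [10] For each $p$ there is $c$ such that every $K_p$-minor-free graph $G$ has at most $c|G|$ edges.

**(T2)** [1, applied repeatedly] For each $p$ and $\delta>0$ there is $M$ such that every $K_p$-minor-free graph $G$ has a set of at most $\delta|G|$ vertices whose deletion leaves components of size at most $M$.

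**(T3)** [14] A $2k$-connected graph with a $K_{3k}$ minor is $k$-linked.

**(T4)** (Two paths theorem [13].) Let $C$ be a cycle in a finite graph. A *$C$-cross* is a pair of disjoint paths that meet $C$ only in their ends, with the four ends alternating on $C$. If there is none, then the subgraph induced by $C$ and the vertices having a 4-fan to $C$ has a plane drawing in which $C$ bounds a face.

The usual statement first replaces parts cut off from $C$ by at most three vertices with cliques on those vertices. Such reductions preserve 4-fans, so they delete no vertex that has one.

**(T5)** Call a graph $D$ a *mixer of capacity $\rho$* if either

- $D$ is 2-connected, contains a triangle, and $\rho=|D|-1$; or
- $D$ is connected, has a vertex of degree at least three, every cut edge has an end of degree one, and $\rho=|D|-2$.

Place at most $\rho$ labelled tokens on distinct vertices of a mixer. By sliding tokens to adjacent empty vertices one can reach every other placement. The two cases are due to Wilson [16] and to Kornhauser, Miller and Spirakis [9].

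## 3. The limit graph

Suppose one of the theorems fails, and let $\kappa$ be the connectivity in its hypothesis. Take $\kappa$-connected counterexamples $G_n$ with $|G_n|\to\infty$. For Theorem 2, let $T_n$ be the $2k$ terminals of an instance with no solution. Otherwise let $T_n=\emptyset$.

There is $p\ge2$ such that no $G_n$ has a $K_p$ minor, and no $G_n$ has a set $Z$ that is the neighbourhood of $p$ components of $G_n-Z$. Indeed, such a set has size at least $\kappa$ and gives a $K_{\kappa,p}$ minor. For large $p$ this settles Theorems 1 and 3. For Theorem 2 take $p=3k$ and use (T3). Given $Z$, join the terminals to $Z$ by disjoint paths. These meet at most $2k$ components, and $k$ other components complete the linkage.

**Lemma 4.** For every $\varepsilon>0$ there is $M$ such that each $G_n$ has disjoint connected sets $C$, called *$\varepsilon$-regions*, with $|C|\le M$ and $|N(C)|\le\varepsilon|C|$, covering all but $\varepsilon|G_n|$ vertices.

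*Proof.* Take $Z$ from (T2); we may assume $Z\neq\emptyset$. Go through the components of $G_n-Z$, contracting one into a neighbour whenever this creates a new edge in $Z$. By (T1), at most $c|Z|$ are contracted.

The neighbourhood of each other component is a clique of the resulting graph on $Z$. That graph is $2c$-degenerate, so it has at most $4^c|Z|$ non-empty cliques. By the choice of $p$, there are $O(|Z|)$ components in total.

Contracting each component to a vertex and applying (T1) gives $\sum_C|N(C)|=O(|Z|)$. So the components with $|N(C)|>\varepsilon|C|$ cover $O(\delta/\varepsilon)|G_n|$ vertices. Choose $\delta$ small. ∎

Let $G^*$ be the ultraproduct of the $G_n$ along a non-principal ultrafilter, and let $T$ be the finite set given by the $T_n$. Any finite subgraph of $G^*$, with the full neighbourhoods of its vertices of finite degree, is reproduced in $G_n$ for *most* $n$, meaning for a set of indices in the ultrafilter. Neighbourhoods without a subscript are now taken in $G^*$.

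**Lemma 5.** $G^*$ has a connected one-ended induced subgraph $H$, disjoint from $T$, such that:

1. all vertices of $H$ have finite degree in $G^*$, and $N(H)$ is finite;
2. $|N(X)|\ge\kappa$ for every finite non-empty $X\subseteq H$;
3. there is a sequence of finite sets $F\subseteq H$ with $|N(F)|=o(|F|)$.

*Proof.* We use the counting idea of Burton and Keane [5]. Call a subset of $G_n$ *$r$-small* if it is connected, has at most $r$ vertices, and all of them have degree at most $r$. For a region $C$, let $C^+$ consist of $G_n[C]$ and one edge to $C$ from each vertex of $N(C)$. Call $v\in C$ *$r$-bad* if it lies in an $r$-small set $X$ such that either $X$ meets $N(C)$, or $X\subseteq C$ and three components of $C^+-X$ meet $N(C)$.

Take a maximal disjoint family of sets of the second kind, and a spanning tree of $C^+$ in which each of them is connected. Each contains a vertex of degree at least three in the subtree spanned by $N(C)$. So the family has at most $|N(C)|$ members. Each vertex lies in boundedly many $r$-small sets. Hence $C$ has at most $f(r)|N(C)|$ $r$-bad vertices, for some function $f$.

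Choose $\varepsilon_r$ with $(1+f(r))\varepsilon_r\le2^{-r-1}$. Then some $v_n\in G_n$ lies, for every $r\geq 1$, in an $\varepsilon_r$-region in which it is not $r$-bad. This gives a vertex $v\in G^*$ and finite sets $C_r\ni v$. Let $H_0$ be the component containing $v$ of the subgraph induced by the vertices of finite degree. It contains every $C_r$, so it is infinite.

Let $X\subseteq H_0$ be finite and connected, with $v\in X$. An *exit* of $X$ is an infinite component of $H_0-X$, or a vertex of $N(H_0)$ whose neighbours in $H_0$ all lie in $X$. For large $r$ the set $X$ is $r$-small, so $X\subseteq C_r$. Distinct exits give distinct components of $C_r^+-X$ meeting $N(C_r)$. So there are at most two exits.

Thus $H_0$ has at most two ends, and at most one vertex of $N(H_0)$ has finitely many neighbours in $H_0$. Choose a finite $X\supseteq T\cap H_0$ so that $H_0-X$ has one or two components, each one-ended. One of them, $H$, contains at least a third of $C_r$ for infinitely many $r$. The sets $C_r\cap H$ give (3).

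If $p$ outside vertices each had infinitely many neighbours in a one-ended component, that component would contain $p$ disjoint finite connected sets adjacent to all of them. This gives a $K_p$ minor. So (1) holds. Property (2) is inherited from $G_n$. ∎

**Lemma 6.** Let $R$ be a ray of $H$. A connected set $Q\subseteq H-R$ with $N_H(Q)$ finite is finite. For each vertex $v$ and integer $b$, only finitely many such sets contain $v$ and have $|N_H(Q)|\le b$.

*Proof.* An infinite $Q$ would contain a ray in a second end. Infinitely many sets as in the second statement would have a pointwise convergent subsequence. The component of $v$ in the limit would be infinite, avoid $R$, and have at most $b$ neighbours in $H$. ∎

## 4. The ray graph

Let $A$ be the set of vertices with infinitely many neighbours in $H$. Let $d\le\infty$ be the supremum of the number of disjoint rays in $H$.

Choose a finite $X_0\subseteq H$ containing all neighbours in $H$ of $N(H)\setminus A$, and the first vertices of $\min(d,\kappa)$ disjoint rays. Let $S_0$ be a minimum set meeting all rays from $X_0$, let $q=|S_0|$, and let $H^\circ$ be the infinite component of $H-S_0$. Then $N(H^\circ)\subseteq S_0\cup A$, and $q$ disjoint rays run from $S_0$ into $H^\circ$. Put $I=\{1,\dots,q\}$.

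If $q<\kappa$, then $q=d$. In that case, by Menger's theorem, every finite subset of $H$ is separated from the end by a set of $q$ other vertices, which we call a *bottleneck*. Between two such sets $C,C'$ in $S_0\cup H^\circ$, with $C'$ far beyond $C$, lies a finite set whose neighbours are in $C\cup C'\cup A$. Hence, whatever $q$ is,
$$2q+|A|\ge\kappa. \tag{1}$$

A *frame* $(K,S)$ consists of a cofinite induced subgraph $K$ of $H$ and a tuple $S=(s_i)_{i\in I}$ that admits a *system*: disjoint rays $R_i\subseteq K$ starting at $s_i$. A *link* of a system is a path between two different rays, or between a ray and $A$, whose internal vertices lie in $K$ and on no ray.

Define a graph $\Gamma$ on $I$ by making $i,j$ adjacent if **some** system has a link between $R_i$ and $R_j$. Let $A_i$ be the set of $a\in A$ that are linked to $R_i$ in some system. Put $A(U)=\bigcup_{i\in U}A_i$ for $U\subseteq I$. Since $H$ is one-ended, $\Gamma$ is connected and $A(I)=A$.

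A frame $(K',S')$ is a *successor* of $(K,S)$ if $K'\subseteq K$ and $K$ contains disjoint $s_i$–$s_i'$ paths meeting $K'$ only in $S'$. This relation is transitive. Systems of a successor extend to systems of $(K,S)$, so $\Gamma$ and the $A_i$ can only shrink. Starting from $(H[S_0\cup H^\circ],S_0)$, fix a successor $(K,S)$ with $K\subseteq H^\circ$ such that they shrink in no further successor.

A *symmetry* is an automorphism $\pi$ of $\Gamma$ with $A_{\pi(i)}=A_i$ for all $i$.

**(R1)** *If $(R_i)$ and $(R_i')$ are systems and each $R'_i$ shares a tail with $R_{\pi(i)}$, then $\pi$ is a symmetry.*

Indeed, far common tails give two successors that differ only by the relabelling $\pi$.

The *tube* of length $L$ is the Cartesian product of $\Gamma$ with an $L$-vertex path, together with $A$. Its *rows* are indexed by $I$, and each $a\in A_i$ is adjacent to all of row $i$.

**(R2)** *There are disjoint rays from $S_0$ into $H^\circ$ along which tubes of every length occur as minors. Row $i$ follows ray $i$, and each $a\in A$ represents itself.*

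To see this, list the edges of $\Gamma$ and the pairs $(i,a)$ with $a\in A_i$, each infinitely often. For the next item, choose a system of the current frame with the required link. Then follow that system to a successor avoiding the link and the current starting vertices. The resulting paths concatenate to rays, with the links occurring one after another.

For $A'\subseteq A$, call $v\in H$ *$A'$-hexagonal* if:

- its neighbours in $H$ are the vertices of a 6-cycle $u_1\dots u_6$;
- there are $y_l,z_l$ (indices modulo 6) such that the neighbours of $u_l$ in $H$ are the vertices of a 6-cycle $v\,u_{l-1}z_{l-1}y_lz_lu_{l+1}$;
- each of $v,u_1,\dots,u_6$ has neighbourhood exactly $A'$ outside $H$.

**Theorem 7 (structure).** One of the following holds, with degrees taken in $\Gamma$.

**(a)** Some $D\subseteq I$ induces a mixer of capacity $\rho$ with $2\rho+2+|A(D)|\ge\kappa$.

**(b)** Some $i$ has $2\deg i+1+|A_i|\ge\kappa$, or has $\deg i\le1$ and $2\deg i+2+|A_i|\ge\kappa$.

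**(c)** Some $i$ has $\deg i=2$ and $|A_i|=\kappa-6$. Moreover, either $\Gamma$ has a cycle $D$ of length at least four with $|A(D)|\ge\kappa-5$, or $H$ has infinitely many $A_i$-hexagonal vertices.

## 5. Proof of the structure theorem

Assume that (a) and (b) fail. By (1), $q\ge2$.

### 5.1. Rerouting

Given a system and $U\subseteq I$, write $R_U=\bigcup_{i\in U}R_i$. Let $J$ be an induced subgraph of $K$ containing $R_U$. A *$U$-cut of $J$* is a set $C$, with one vertex on each ray of $R_U$, such that $J-C$ has no path from a vertex of $R_U$ before $C$ to one after $C$. By default $J=K[R_U]$.

The raywise minimum and maximum of two $U$-cuts are $U$-cuts, as one checks on paths meeting $R_U$ only in their ends. Call $U$ *tight* if almost every vertex of $R_U$ lies in a $U$-cut. Its rays then have induced tails. By taking maxima, cuts through far vertices can be chosen far along every ray.

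**Lemma 8.** Let $\emptyset\ne U\subsetneq I$ and $2|U|+|A(U)|<\kappa$. In any system, the rays indexed by $U$ can be changed so that $U$ is tight and almost every vertex of $K-R_U$ is joined in $K-R_U$ to some $s_j$ with $j\notin U$.

*Proof.* Consider sets $B$ with $R_{I\setminus U}\subseteq B\subseteq K$ such that every component of $K[B]$ meets $R_{I\setminus U}$, and $K-B$ has disjoint rays from the $s_i$, $i\in U$. The space of such families of rays is compact, so Zorn's lemma gives a maximal $B$. Take the new rays in $J=K-B$, and let $E$ be the union of the $U$-cuts of $J$.

If $v\in J$ has a neighbour in $B$, then $J-v$ contains no such family. By Menger's theorem, $v\in E$.

Let $Q$ be a component of $J-E$. All its neighbours in $K$ lie in $E$. It has at most two on each ray, since otherwise it would bypass a cut through a middle one. By Lemma 6, $Q$ is finite. If $Q$ had no neighbour in $H-K$, then $|N(Q)|\le2|U|+|A(U)|<\kappa$. So every such $Q$ is adjacent to the finite set $H-K$. Hence $J-E$ is finite, and both conclusions follow. ∎

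The *parts* of $I$ are the vertex sets of the components formed by the edges of $\Gamma$ that lie in triangles, including singletons. An edge between different parts is *free*. It lies in no triangle.

**Lemma 9.** There is a system in which every part is tight, and almost every vertex of $K-R_I$ lies in a component of $K-R_I$ adjacent to rays from two different parts. If $I$ is a single part, then $\Gamma$ has a cut vertex.

*Proof.* Suppose first that there are several parts. Each part $U$ has $2|U|+|A(U)|<\kappa$. For a singleton this holds because (b) fails. Otherwise $U$ and one neighbour induce a mixer of capacity $|U|-1$, and it holds because (a) fails. Apply Lemma 8 to each part in turn. Its conclusions depend only on $R_U$, so they persist, and they give the result.

Now suppose $I$ is a single part. By (1) and the failure of (a), $\Gamma$ has a cut vertex $h$. Also $\Gamma$ is a mixer of capacity $q-2$, so $2q+|A|\le\kappa+1$. Split $I\setminus\{h\}$ into non-empty sets $U_1,U_2$ with no edge between them. Each has at least two elements, since every vertex lies in a triangle. Thus $5\le q<\kappa$, and
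$$2|U_l|+|A|\le\kappa-5,\qquad \kappa-|A|\ge9.$$

Apply Lemma 8 to $U_1\cup\{h\}$, and call the resulting $h$-th ray $Q_1$. Then apply it to $U_2\cup\{h\}$, and call the new $h$-th ray $Q_2$. No system has a link from $U_1$ to $U_2$. So almost all neighbours of $R_{U_l}$ in $K$ lie on $Q_l$.

Take two far bottlenecks, meeting $Q_2$ in $u$ and $u'$. Let $M$ be induced by $u,u'$ and the vertices between the bottlenecks that are not in $R_{U_1\cup U_2}$.

*Claim.* Let $X\subseteq M-\{u,u'\}$ be non-empty, with no neighbour in $R_{U_2}$. If $|X|=1$ or $|N_M(X)|\le3$, then $|N_M(X)|\ge5$. The same holds with the indices 1 and 2 exchanged.

If $X$ misses $Q_1$, then $|N_M(X)|\ge\kappa-|A|$. Otherwise let $x,y$ be the vertices of $Q_1$ just before its first and just after its last vertex in $X$. By hypothesis, $Q_1[x,y]\subseteq X\cup N_M(X)$. Take far $(U_1\cup\{h\})$-cuts $C\le C'$ through $x$ and $y$, in the system containing $Q_1$. Add to $X$ the vertices of $R_{U_1}$ strictly between them. The resulting set has at most $2|U_1|+|N_M(X)|+|A|$ neighbours. This proves the claim.

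Form $M^+$ by adding vertices $w_1,w_2$, where $w_l$ is adjacent to $u$, $u'$ and every vertex of $M$ with a neighbour in $R_{U_l}$. A cross for the cycle $uw_1u'w_2$ would give a system with a link from $U_1$ to $U_2$, so there is none.

Every non-empty connected set off this cycle has at least four neighbours in $M^+$. This follows from the claim unless the set is adjacent to both $w_1$ and $w_2$. In that case it meets $Q_2$, which supplies two more neighbours. By (T4), $M^+$ is planar with a face of length four, so it has at most $3|M^+|-7$ edges.

Let $e(v)$ be the number of neighbours of $v$ in $\{w_1,w_2\}$. Since $u,u'$ have neighbours in $M$, the edge bound gives
$$\sum_{v\in M-\{u,u'\}}\bigl(\deg_Mv+2e(v)-6\bigr)\le0.$$
For $e(v)=0,1,2$ we have $\deg_Mv\ge9,5,2$ respectively. Hence $e(v)=2$ for every $v$ in the sum, and all these vertices lie on both $Q_1$ and $Q_2$.

So $K-R_I$ is finite, and $Q_1,Q_2$ share a tail. Far cuts of the two sides through the same vertex of that tail combine to an $I$-cut. Thus $I$ is tight. ∎

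Fix a system as in Lemma 9.

### 5.2. Sheets are planar

The rays adjacent to a component of $K-R_I$ form a clique in $\Gamma$. So a component adjacent to two parts is adjacent to exactly two rays $R_i,R_j$, and $ij$ is free.

For a free edge $ij$, the *sheet* $\Sigma_{ij}$ consists of $R_i\cup R_j$, the edges between these rays, and all components adjacent to both, with their attaching edges. Its vertices and edges outside $R_i\cup R_j$ are *inner*. The neighbours in $A$ of an inner vertex lie in $A_i\cap A_j$. We note that
$$|A_i\cap A_j|\le\kappa-6,\quad\text{and the transposition $(i\,j)$ is not a symmetry.} \tag{2}$$
If $q\ge3$, one of $i,j$ has a second neighbour, which is not adjacent to the other. Then (2) follows because (b) fails. If $q=2$, then $|A_i|,|A_j|\le\kappa-5<|A|$, so neither set contains the other, and again (2) follows.

**Lemma 10.** The subgraph of $\Sigma_{ij}$ induced by any far finite set can be drawn in a disc with its ray vertices on the boundary, in the order of $R_i$ forwards followed by $R_j$ backwards.

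*Proof.* Write $R_i(a,b)$ for the open segment between $a$ and $b$. By (R1) and (2):

$(*)$ If $a<b$ on $R_i$ and $c<d$ on $R_j$, then $K$ has no disjoint paths $a$–$d$ and $b$–$c$ whose interiors avoid $R_I\setminus R_i(a,b)$.

Consider crosses in the sheet: pairs of disjoint paths, meeting the rays only in their ends, with the ends alternating in the stated order. We show that no cross has four far ends.

By $(*)$, a cross cannot have two ends on each ray. If all four ends lie on $R_i$, both paths have inner vertices. A shortest path in the sheet from those vertices to $R_j$, avoiding $R_i$, then gives a cross with three ends on $R_i$. So, by symmetry, suppose we have disjoint paths $P$ from $x$ to $y$ and $P'$ from $u$ to $z$, where $x<u<y$ on $R_i$, $z\in R_j$, and $u$ is far.

Call a vertex of $R_i$ *marked* if it has a link to a third ray or to $A\setminus A_j$. No system has a link from its $j$-th ray to the same target, since $ij$ lies in no triangle. So the interior of a marking link lies in a component not adjacent to $R_j$. No vertex of $R_i(x,y)$ is marked, as we see by rerouting $R_i$ through $P$.

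Take a shortest path from the interior of $P$ to $(P'-u)\cup R_j$ in $\Sigma_{ij}-R_i$. By $(*)$ it ends on $P'-u$, say at $z_0$.

Let $x'$ be the last marked vertex at or before $x$, or $s_i$ if there is none. Let $y'$ be the first marked vertex at or after $y$, and put $P^*=\emptyset$. If there is no such vertex, one-endedness gives infinitely many disjoint links from $R_i$ to $R_j$. In that case let $P^*$ be one that avoids the paths chosen so far, starts after $y$ and ends after $z$, and let $y'$ be its first vertex. Put $Z=(R_I\setminus R_i(x',y'))\cup P^*$.

A *tripod* consists of two connected sets $W_1,W_2$ and three paths in $K$, all five pairwise disjoint, such that:

- the paths, called *legs* and possibly trivial, run from three vertices, called *tops*, to $x',y',z$;
- both $W_1$ and $W_2$ are adjacent to every top, and $u\in W_1\cup W_2$;
- only $x',y',z$ lie in $Z$.

The paths above give a tripod with tops $x,y,z_0$. Choose a tripod whose legs have minimum total length.

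Suppose the component $Q$ of $u$ in $K$ minus the tops misses $Z$. It is finite by Lemma 6. Its neighbours in $A$ lie in $A_i\cap A_j$, because $R_i(x',y')$ has no marked vertex. By (2) and Lemma 5(2), $Q$ is adjacent to $H-K$. It has at most $3+|H-K|$ neighbours in $H$. By Lemma 6 there are only finitely many such sets, contrary to $u$ being far.

So some path avoiding the tops joins $W_1\cup W_2$, say $W_1$, to a vertex $w$ of $Z$ or of a leg. Take a shortest one. If $w$ is on a leg, add the interior of the path to $W_1$ and the part of the leg before $w$ to $W_2$. This shortens the leg, a contradiction.

Hence $w\in Z\setminus\{x',y',z\}$. We can join $w$ to any one of $x',y',z$ through $W_1$, and disjointly join the other two through $W_2$. Each possibility for $w$ gives a contradiction.

- If $w$ lies on a third ray, the pairings $wx'$ and $(wz,\,x'y')$ put $ij$ in a triangle.
- If $w\in R_j\cup P^*$, extend along $P^*$ to $R_j$ if necessary. One of the pairings contradicts $(*)$.
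- If $w>y'$ on $R_i$ and $P^*\ne\emptyset$, the path $wz$ and the path $x'y'$ followed by $P^*$ contradict $(*)$.
- If $w<x'$ on $R_i$, then $x'$ is marked. Reroute $R_i$ through the path $wy'$. The path $zx'$ followed by the marking link is a forbidden link from $R_j$. The case $w>y'$ with $y'$ marked is symmetric.

In the last case the paths are disjoint as required. The interior of the marking link lies in a component of $K-Z$ not adjacent to $R_j$. The interiors of the other paths lie in components that are adjacent to $R_j$.

Thus there is no cross with its ends on suitable tails of $R_i,R_j$. Almost every inner vertex has a 4-fan to those tails in the sheet minus the initial segments. Otherwise it lies in a connected set of inner vertices with at most three neighbours in $H$ outside a fixed finite set, namely $H-K$ together with the initial segments. By (2) and Lemma 5(2), that set is adjacent to the fixed set, and Lemma 6 applies.

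Given a far finite set, add these fans and long segments of the two tails. Close the segments to a cycle with two edges, and apply (T4). ∎

### 5.3. Parts have an interval structure

The next lemma adapts the description of minimum cuts by strong components [12].

**Lemma 11.** Each part $U$ can be partitioned into *orbits*, and almost all edges of $R_U$ can be given integer *times*, so that:

1. Times increase strictly along each ray. Edges on rays from different orbits have different times.
2. Give each far vertex of $R_U$ the closed interval between the times of its two ray edges. Then adjacent vertices have intersecting intervals.
3. Each orbit $O$ is connected in $\Gamma$, and every vertex outside $O$ is adjacent to all or none of $O$. Symmetries act transitively on $O$.

*Proof.* Work beyond a cut after which every vertex lies in a cut. Let $e^-(v)$ and $e^+(v)$ be the ray edges before and after $v$. Form a digraph on the ray edges, with an arc $e^-(u)\to e^+(v)$ whenever $u=v$ or $uv$ is an edge between different rays.

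If $e^+(v)$ lies before a cut, then so does $e^-(u)$. It follows that each edge can be reached from only finitely many others, and that a strong component contains at most one edge of each ray. Number the strong components by distinct integers compatibly with the arcs, and use these as times. This gives (2) and the first statement of (1).

Consider a directed cycle. Replacing its ray edges by the edges $uv$ that define its arcs permutes the corresponding tails cyclically. By (R1) this permutation is a symmetry. Its support is connected in $\Gamma$. Since it fixes everything else, every other vertex is adjacent to all or none of its support. The orbits of the group generated by these permutations are unions of overlapping supports, or singletons. They satisfy (1) and (3). ∎

Let $O_i$ be the orbit of $i$, and put
$$c_i=2|O_i|+2|N_\Gamma(O_i)|+|A_i|.$$
No orbit is all of $I$, since a finite graph with a cut vertex is not vertex-transitive. If $|O_i|\ge2$, then $O_i\cup N_\Gamma(O_i)$ induces a 2-connected graph with a triangle, and no free edge meets $O_i$. Since (a) and (b) fail,
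$$c_i\le\kappa,\quad\text{with equality only if } O_i=\{i\}\text{ and }\deg i\ge2. \tag{3}$$

### 5.4. The count

Let $F\subseteq H$ be a far finite set, and let $F^+=F\cup N_H(F)$. Write $\lesssim$ for an inequality up to an error $O(|N(F)|)$, with constants independent of $F$. Put $n_i=|F\cap R_i|$. For a free edge $ij$, let $n_{ij}$ count the inner vertices of $\Sigma_{ij}$ in $F$.

For $j\in N_\Gamma(O_i)$, define $b_{ij}$ as follows.

- If $ij$ is free, it counts the inner edges of $\Sigma_{ij}$ incident with $F\cap R_i$.
- Otherwise it counts the pairs in $(F\cap R_i)\times(F^+\cap R_j)$ whose intervals intersect.

For $v\in F\cap R_i$, consider the vertices of $R_{O_i}$ whose intervals are contained in that of $v$. Let $X_v$ be the component containing $v$ of the graph they induce. The sets $X_v$ are finite and pairwise disjoint, so all but $|N(F)|$ of them lie in $F$. Each has at most two neighbours on each ray of $O_i$. Summing $|N(X_v)|\ge\kappa$ gives
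$$\kappa n_i\lesssim(2|O_i|+|A_i|)n_i+\sum_{j\in N_\Gamma(O_i)}b_{ij}. \tag{4}$$

If $ij$ is not free, then $b_{ij}\lesssim n_i+n_j$. Indeed, charge each pair to the member whose interval ends first. That endpoint is interior to the other interval, and so determines the pair. Put $x_{ij}=0$ in this case.

If $ij$ is free, draw $\Sigma_{ij}[F^+]$ as in Lemma 10. Include up to three more ray vertices if needed, and add edges to obtain a simple triangulation of the disc whose boundary cycle consists of the ray vertices. Only $O(|N(F)|)$ boundary edges are added. By Euler's formula,
$$\#\{\text{non-boundary edges}\}\lesssim n_i+n_j+3n_{ij}. \tag{5}$$
Let $x_{ij}$ be the sum of:

- $\deg_Hv-6$ over the inner vertices $v\in F$, each term being non-negative by (2);
- the number of ends in $F^+\setminus F$ of inner edges of the drawing;
- twice the number of added non-boundary edges.

Counting ends of edges in (5), we obtain in both cases
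$$b_{ij}+b_{ji}+x_{ij}\lesssim2(n_i+n_j). \tag{6}$$
Adding all the inequalities (4) and (6) gives
$$\sum_i(\kappa-c_i)n_i+\sum_{ij}x_{ij}\lesssim0. \tag{7}$$

If $q=2$, take $F$ between two distant bottlenecks. Then $|N(F)|$ is bounded and $n_1$ is arbitrarily large, contrary to (3) and (7). So $q\ge3$.

Now let $F$ run through the sets of Lemma 5(3), with a fixed finite set removed, and write $o$ for $o(|F|)$. Passing to a subsequence, assume $n_i/|F|\to\nu_i$ and $n_{ij}/|F|\to\nu_{ij}$. These limits sum to one. All terms in (7) are non-negative. Therefore:

- every $x_{ij}=o$;
- (4) and (6) are equalities up to $o$;
- $\nu_i>0$ implies $c_i=\kappa$;
- $\nu_i=0$ implies $b_{ij}=o$ for all $j$.

For $A'\subseteq A$ with $|A'|=\kappa-6$, call the following sets *good*: the inner vertices in $F$ of a sheet with $A_i\cap A_j=A'$, and the sets $F\cap R_i$ where $i$ has degree two, lies in no triangle, and has $A_i=A'$.

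In a good set every vertex has $\deg_Hv\ge6$, and $\sum(\deg_Hv-6)=o$. This follows from $x_{ij}=o$ for the first kind, and from equality in (4) for the second. Call a vertex of a good set *regular* if $\deg_Hv=6$ and no face at it, in any of the triangulations, contains an added edge. The irregular vertices of a good set have total degree $o$.

A regular vertex has neighbourhood $A'$ outside $H$ and is surrounded by six triangles of $H$. If its six neighbours are regular too, it is $A'$-hexagonal.

**Case 1: some $\nu_{ij}>0$.** Since $x_{ij}=o$, the set $A'=A_i\cap A_j$ has size $\kappa-6$. By (3), any $l\in\{i,j\}$ of degree at least two has degree exactly two and $A_l=A'$, so $F\cap R_l$ is good. There is at least one such $l$. Any $l$ of degree one has $\nu_l=0$, so only $o$ inner edges of the drawing meet $R_l$. Thus all but $o$ inner vertices of this sheet in $F$ are $A'$-hexagonal, and (c) holds.

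**Case 2: all $\nu_{ij}=0$.** Suppose $\nu_i>0$ and $\nu_j=0$ for an edge $ij$. Equality in (6) gives $b_{ij}=2n_i+o$. But $b_{ij}\le n_i+o$, by the charging bound or by (5). This is impossible. Hence all $\nu_i>0$, all $c_i=\kappa$, and $\Gamma$ has minimum degree at least two.

Let $D$ be an end block of $\Gamma$, or $\Gamma$ itself if it is 2-connected. Let $i\in D$ not be a cut vertex of $\Gamma$. Then $2|D|+|A(D)|\ge c_i=\kappa$, so $D$ has no triangle, as (a) fails. Hence $i$ is not adjacent to all of $D-i$, and $2|D|+|A(D)|\ge\kappa+2$. Since (a) fails, $D$ is a cycle, of length at least four.

Take three consecutive vertices $h,i,j$ of $D$ that are not cut vertices. Each has degree two, and $|A_h|=|A_i|=|A_j|=\kappa-6$. If these three sets are not all equal, then $|A(D)|\ge\kappa-5$. Otherwise the three rays give good sets. Inner vertices in $F$ have total degree $o$, so all but $o$ vertices of $F\cap R_i$ are $A_i$-hexagonal. Either way (c) holds. This proves Theorem 7. ∎

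## 6. Back to finite graphs

### 6.1. Tokens

We construct connected sets in a sufficiently long tube, from left to right. A *token* is a set that is being extended along a row. Using a fresh column, a token can slide to an adjacent empty row. It can *touch* (become adjacent to) a token on an adjacent row, or a vertex of $A_i$ if it is on row $i$. We can end a token, or start one on an empty row. We can also *replace* a token by a new one on the same row, which then touches it.

Since $\Gamma$ is connected, unlabelled tokens can be moved to any set of rows of the right size. If the tokens form two non-empty groups, we can *join* some token of one group to some token of the other, along a shortest path in $\Gamma$ between the groups, and end both.

A *station* $(D,\rho,A')$ is either a mixer $D$ of capacity $\rho$ with $A'=A(D)$, or a star $D=\{i\}\cup N_\Gamma(i)$ with $\rho=\deg i$ and $A'=A_i$. Tokens in a star rest on the leaves. By (T5), or by moving through the centre of the star:

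**(S1)** With at most $\rho$ tokens in $D$, any two can touch, and any one can touch any vertex of $A'$.

**(S2)** Any $\rho-1$ or fewer tokens can be rearranged arbitrarily. In a mixer, so can $\rho$ tokens.

In every case Theorem 7 gives a station with
$$2\rho+2+|A'|\ge\kappa. \tag{8}$$

**Proof of Theorem 3.** Here $\kappa=2s+3$, so (8) gives $\rho+|A'|\ge s+1$. If $\rho=0$, use $A'$ and $m$ vertices of the single row. Otherwise run $\rho-1$ tokens in $D$. Start and end $m$ further tokens one after another, each touching these tokens and all of $A'$. This gives a $K_{s,m}$ minor in most $G_n$, a contradiction. ∎

For the other two theorems, fix a model of a long tube as in (R2). Choose a set $S^+$ with one vertex far along each of its rays, and extend the rows so that they run from $S_0$ to $S^+$. Call $\Pi=S_0\cup S^+\cup A$ the *ports*. If $q\ge\kappa$, let $X$ be the set of all other vertices of the model. If $q<\kappa$, choose $S^+$ to be a bottleneck far beyond another bottleneck, and let $X$ be the whole set between $S_0$ and $S^+$. We regard these finite sets as subsets of $G_n$ for most $n$.

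### 6.2. Proof of Theorem 1

Here $\kappa=t+1$. Say that a station has *$r$ return paths* if a long block of consecutive columns of $D$ has $r$ resting positions at its right end joined to $r$ resting positions at its left end. The joining paths must be disjoint, avoid $A'$, and otherwise avoid the block.

**Lemma 12.** If $r\le\rho$ and $r\le\kappa-|A'|-|D|$, then the station has $r$ return paths in most $G_n$.

*Proof.* Put $g=\max(0,\kappa-q-|A|)$. There are $g$ disjoint $S_0$–$S^+$ paths in $G_n-X-A$. Otherwise $q<\kappa$, and a separator $Z$ has size less than $g$, which is at most $q$ by (1). Then $Z$, $A$ and a bottleneck inside $X$ form a set of fewer than $\kappa$ vertices separating $S_0\setminus Z$ from $S^+\setminus Z$ in $G_n$. This is impossible.

We have three kinds of route: the $q-|D|$ rows outside $D$, the vertices of $A\setminus A'$, and these $g$ paths. There are at least $\kappa-|A'|-|D|$ in total. Select $r$ of them.

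Start $r$ tokens rightwards from the right end of the block, and run a token past the block on each selected row. Join each passing token to one of the new tokens. For each selected vertex of $A\setminus A'$, bring a remaining token to a row adjacent to it and end the token there. Slide the rest to the ends of the selected outside paths. Do the same on the left. ∎

It suffices to find a set $A'\subseteq A$ and $N=\kappa-1-|A'|$ pairwise adjacent branch sets, each adjacent to all of $A'$, together with separate paths that make $A'$ a clique.

**Outcome (a), or (b) with $\deg i\ge2$.** For a mixer, $N\le2\rho+1$; put $h=\rho+2$. For a star, $N\le2\rho$; put $h=\rho+1$. Let $r=\max(0,N-h)$. Then $r\le\rho-1$, and Lemma 12 supplies $r$ return paths if $r>0$. They enter the block from the left as tokens $B_1,\dots,B_r$.

There is room for one more token, which we use repeatedly to join each two vertices of $A'$ by a path. Now consider the sequence
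$$B_1,\dots,B_r,\ M_1,\dots,M_h,\ B_1',\dots,B_r'.$$
Start tokens until its first $\rho$ terms are present. Repeatedly let all present tokens touch each other and all of $A'$, and then replace the oldest by the next term. When the sequence is exhausted and the final touching is done, end the remaining $M_j$. By (S2), connect each $B_l'$ to the return path of $B_l$, so that they form one branch set.

Terms at distance at most $\rho$ in the sequence are adjacent. The distances from $M_j$ to $B_l$ and to $B_l'$ sum to $r+h\le2\rho+1$, so $M_j$ is adjacent to that branch set. For a star we now have $r+h\ge N$ pairwise adjacent sets.

For a mixer only the pair $M_1,M_{\rho+2}$ is missing. We modify the two replacements made when $M_1,\dots,M_\rho$ are present; note that $\rho\ge2$. Use (T5) to put $M_1,M_2$ on two vertices of a triangle whose third vertex is empty. For a mixer of the second kind, put them instead on two leaves of a $K_{1,3}$ whose centre and third leaf are empty.

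Start $M_{\rho+2}$ on the empty triangle vertex or leaf, and let it touch $M_1$ and $M_2$. Replace $M_1$ by $M_{\rho+1}$, let this touch $M_2$, and end $M_2$. This supplies the missing adjacency and loses none.

**Outcome (b) with $\deg i\le1$.** Take $A'=A_i$. If $\deg i=0$, then $N\le1$ and one vertex of row $i$ suffices. If $\deg i=1$, then $N\le3$. Take three consecutive vertices of row $i$, and join the first to the third through the neighbouring row. Other vertices of row $i$ make $A'$ a clique.

**Outcome (c) with a cycle.** Take $A'=A(D)$, so $N\le4$. Three tokens on a cycle of length at least four can touch pairwise and can each visit every row. Replace one by a fourth token and repeat. Single tokens elsewhere make $A'$ a clique.

**Outcome (c) with hexagonal vertices.** Take $A'=A_i$, so $N=5$. Choose hexagonal vertices $v_0,\dots,v_{|A'|}$ at pairwise distance at least five in $H$, with surrounding 6-cycles $C_0,\dots,C_{|A'|}$. The graph $G'=G_n-A'$ is 6-connected. Let $G''$ be obtained from it by deleting all the $v_j$.

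$G''$ is 4-connected. Indeed, a cycle $C_j$ meeting two sides of a separator contains two of its vertices. For a separator of size at most three, this happens for at most one $j$. Adding that $v_j$ would give a separator of $G'$ of size at most four.

Suppose $G''$ is planar. Then every triangle bounds a face. At a vertex $u_l$ of $C_j$, four triangles occupy four of the five corners. The fifth corner is $u_{l-1}u_lu_{l+1}$. It lies in the face at $u_lu_{l+1}$ other than $u_lz_lu_{l+1}$, and so does the fifth corner at $u_{l+1}$. Hence each $C_j$ bounds a face. Then $G'$ is planar, contrary to its minimum degree.

By (T4), $G''$ therefore has a $C_0$-cross. Split $C_0$ into four arcs, each containing one end of the cross. With the cross and $v_0$, these give a $K_5$ minor whose branch sets are each adjacent to all of $A'$. Contract the other $v_j$ into distinct vertices of $A'$ to make $A'$ a clique.

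In every case most $G_n$ have a $K_t$ minor, a contradiction. ∎

### 6.3. Proof of Theorem 2

**Lemma 13.** For most $n$ there is no set $Z$ of fewer than $\kappa$ vertices such that a component of $G_n-X-Z$ meets $T_n$ and avoids $\Pi$.

*Proof.* Suppose such sets $Z_n$ and components $Q_n$ exist for most $n$. Since $G_n$ is $\kappa$-connected, $Q_n$ contains a vertex $u\in N(X)\setminus\Pi$, which we may take independent of $n$. No such vertex exists if $q<\kappa$. So $q\ge\kappa$ and $u\in H^\circ$.

Let $Z\subseteq G^*$ be the finite set given by the $Z_n$, and let $Q$ be the component of $u$ in $H^\circ-X-Z$. Each vertex of $Q$ lies in $Q_n$ for most $n$. One of the $q$ tails starting in $S^+$ avoids $Z$. If $Q$ is infinite, it contains this tail and hence a port, which is impossible.

If $Q$ is finite, its neighbours lie in $X\cup Z\cup\Pi$. Since $Q_n$ avoids $\Pi$, we get $Q_n=Q$ for most $n$. But $Q$ contains no terminal. ∎

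Take a station satisfying (8), and shrink $A'$ to size $2k$ if it is larger. Put $\tau=2k-|A'|$. If $\kappa=2k+3$, then
$$\tau\le2\rho-1\quad\text{or}\quad\tau=\rho=0.$$
In the bounded-degree case, $\kappa=2k+2$ and $A=\emptyset$. We may assume $k\ge3$, since 6-connected graphs are 2-linked by the two paths theorem. Then Theorem 7 gives a star with $\tau\le2\rho-1$ or a mixer with $\tau\le2\rho$.

**Entering the tube.** Put $\beta=|D|-\rho\in\{1,2\}$. Form a digraph from $G_n-X$ by directing each edge both ways and deleting all arcs that leave ports. Add two sets $\Lambda,\Lambda^+$ of $q-\beta$ new vertices each. Add all arcs
$$S_0\to\Lambda,\qquad S^+\to\Lambda^+,\qquad A\setminus A'\to\Lambda\cup\Lambda^+,\qquad \Pi\setminus A'\to A'.$$
The set $\Lambda\cup\Lambda^+\cup A'$ of *targets* has size at least $2\rho+|A'|\ge2k$.

There are $2k$ disjoint paths from the terminals to the targets. Otherwise let $Z$ be a separator with $|Z|<2k$. Some target is outside $Z$. So the ports reachable from the terminals while avoiding $Z$ all lie in $S_0$ or all lie in $S^+$, say in $S_0$. If there are any, then $\Lambda\subseteq Z$, and we replace $\Lambda$ by $S_0$. This gives a set of at most $2k-1+\beta<\kappa$ vertices that contradicts Lemma 13.

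We now realize the added arcs near the ends of the tube. Paths reaching $S_0$ or $S^+$ become left or right tokens. For each arc used from one of these sets to $a\in A'$, slide some token on that side to a row adjacent to $a$, and end its path at $a$.

Each side now has an empty row, which can be moved anywhere. So a path reaching $A\setminus A'$ can be continued as a token on its assigned side. If that path is assigned to $a\in A'$, continue it on the left and then end some left token at $a$.

Now each vertex of $A'$ ends the path of one terminal. The other terminals have become $x$ left tokens and $y$ right tokens, with $x+y=\tau$ and $x,y\le q-\beta$.

**Entering the station.** We arrange that at most $\rho$ tokens enter a long block of $D$ from each side. This is immediate unless, say, $x>\rho$.

In that case put $\rho$ left tokens in $D$. Run the other $x-\rho\le q-|D|$ past the block on rows outside $D$. Start $\tau-\rho\le\rho$ new tokens rightwards from the right end of the block. Join each passing token to a new token, and slide the remaining $y$ new tokens to meet the right tokens.

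**Completing the linkage.** By (S1), join every pair whose tokens enter from the same side, and every pair consisting of a token and a vertex of $A'$. At most $\tau/2$ pairs have tokens on opposite sides.

If $\tau\le2\rho-1$, there are at most $\rho-1$ such pairs. So there is room for a spare token, which we use repeatedly to join the pairs within $A'$. If $\rho=0$, join those pairs through distinct vertices of the single row. In the remaining case $A'=\emptyset$ and $D$ is a mixer. Finally, (S2) joins the pairs on opposite sides.

This solves the linkage problem in most $G_n$, a contradiction. ∎
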